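\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{lmodern}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\setlist[enumerate,1]{itemsep=0pt,label=(\alph*)}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\Poiss}{\mathrm{Poiss}}
\newcommand{\dtv}{\mathrm{d}_{\mathrm{TV}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Unif}{\mathrm{Unif}}
\newcommand{\RT}{\mathrm{RT}}
\newcommand{\Conj}{\mathrm{Conj}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\kS}{\mathfrak{S}}
\newcommand{\kA}{\mathfrak{A}}
\newcommand{\kE}{\mathfrak{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
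\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Cutoff profiles for all conjugacy classes of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every permutation of $n$ points, we determine the best exponent in a uniform exponential character bound, up to an error $O(1/\ln n)$. The exponent is the one conjectured by Teyssier. The proof is a weighted count of ribbon tableaux, with one weight for each Frobenius coordinate.

Refining this bound, we find the asymptotic total variation distance to stationarity of the random walk generated by an arbitrary conjugacy class. From the third step on, the profile is Poissonian, with no assumption on the cycle type. At the second step, it is an explicit function of the numbers of fixed points and of $2$-cycles. This proves the cutoff conjecture of Olesker-Taylor, Teyssier and Thévenin, and the conjecture of Teyssier and Thévenin on the classes that mix in two steps.
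\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Some history}

Let $\Conj^*(\kS_n)$ be the set of conjugacy classes of the symmetric group $\kS_n$ other than $\{\Id\}$, and let $f_i$ be the number of $i$-cycles of a permutation or of a class. A product of $t$ independent uniform elements of $\cC\in\Conj^*(\kS_n)$ has law $\Unif_\cC^{*t}$. It lies in a coset $\kE(\cC,t)$ of the alternating group $\kA_n$, and we study
\begin{equation}
\dd(\cC,t)=\dtv\left(\Unif_\cC^{*t},\Unif_{\kE(\cC,t)}\right).
\end{equation}

The subject starts with the cutoff for random transpositions, due to Diaconis and Shahshahani \cite{DS81}. Cutoff was later proved for $k$-cycles with $k=o(n)$ \cite{BSZ11,Hou16}, and for all classes of support $o(n)$ \cite{BS19}. Olesker-Taylor, Teyssier and Thévenin \cite{OTTT25} proved it for classes with order $n$ fixed points, at time
\begin{equation}
t_\cC=\frac{\ln n}{\ln(n/f_1(\cC))}.
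\end{equation}
The cutoff profile was found for transpositions in \cite{Tey20} and for cycles of length $o(n)$ in \cite{NOT22}. Our starting point is the following generalization, due to Teyssier.

\begin{theorem}[{\cite[Theorem~1.1]{Tey26a}}]\label{thm:known}
Fix $\delta>0$ and $a\in\bbR$. Suppose that, along an infinite set of values of $n$, the classes $\cC_n\in\Conj^*(\kS_n)$ and the integers $t_n$ satisfy $f_1(\cC_n)\geq\delta n$ and $t_n=t_{\cC_n}(1+\frac{a+o(1)}{\ln n})$. Then $\dd(\cC_n,t_n)\to\dtv(\Poiss(1),\Poiss(1+e^{-a}))$.
\end{theorem}

An earlier arXiv version of \cite{OTTT25} states this profile for $f_1\geq n/(\ln n)^{1/4}$. Much less is known for classes with fewer fixed points. When $f_1$ is a power of $n$, the general character bounds of \cite{LS08,TT24,OTTT25} place the mixing time between roughly $t_\cC$ and $2t_\cC$. Cutoff is known if the shortest non-trivial cycle has length tending to infinity \cite[Theorem~1.13]{TT24}, and it is conjectured in \cite[Section~1.1]{OTTT25} for all classes with $f_1/\sqrt n\to\infty$.

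At the other end of the scale, Larsen and Shalev \cite{LS08} showed that classes without fixed points mix in two or three steps. Teyssier and Thévenin conjectured that a class mixes in two steps exactly when $f_1=o(\sqrt n)$ and $f_2=o(n)$ \cite[Conjecture~1.12]{TT24}. They proved this for classes without fixed points and for classes with $o(\sqrt n)$ cycles.

\subsection{Main results}

Our first result removes the assumption on the class from Theorem~\ref{thm:known}.

\begin{theorem}\label{thm:main}
As $n\to\infty$, uniformly over all $\cC\in\Conj^*(\kS_n)$ and all integers $t\geq3$,
\begin{equation}
\dd(\cC,t)=\dtv\left(\Poiss(1),\Poiss\left(1+n\left(f_1(\cC)/n\right)^t\right)\right)+o(1).
\end{equation}
\end{theorem}

At time $t=t_\cC(1+a/\ln n)$ we have $n(f_1/n)^t=e^{-a}$, so this is the same profile as before. No class mixes in one step, since each one is a vanishing fraction of $\kS_n$. This leaves $t=2$, where the limit is different. For $u\geq0$ and $v\in[0,1]$, let $Z^{u,v}=(Z_k^{u,v})_{k\geq1}$ be given by
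\begin{equation}\label{eq:Z}
Z_k^{u,v}=Y_k+2Y_k',\qquad Y_k\sim\Poiss\left(\frac{1-v^{2k}}{k}+uv^{k-1}\right),\qquad Y_k'\sim\Poiss\left(\frac{v^{2k}}{2k}\right),
\end{equation}
where all the Poisson variables are independent and $0^0=1$. Let $\Psi(u,v)$ be the total variation distance between the laws of the sequences $Z^{u,v}$ and $Z^{0,0}$, and set $\Psi(\infty,v)=1$. Note that $\Psi(u,0)=\dtv(\Poiss(1),\Poiss(1+u))$.

\begin{theorem}\label{thm:two}
Let $\cC_n\in\Conj^*(\kS_n)$. Suppose that, along an infinite set of values of $n$, we have $f_1(\cC_n)^2/n\to u\in[0,\infty]$ and $2f_2(\cC_n)/n\to v\in[0,1]$. Then
\begin{equation}
\dd(\cC_n,2)\to\Psi(u,v).
\end{equation}
\end{theorem}

The two conjectures above follow. The $L^2$ part of the first one is treated in Section~\ref{s:L2}.

\begin{corollary}\label{cor:conj}
Let $\cC_n\in\Conj^*(\kS_n)$.
\begin{enumerate}
\item If $f_1(\cC_n)\geq\sqrt n$, then for every $\varepsilon\in(0,1)$ we have
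\[
\dd(\cC_n,\lfloor(1-\varepsilon)t_{\cC_n}\rfloor)\to1\qquad\text{and}\qquad\dd(\cC_n,\lceil(1+\varepsilon)t_{\cC_n}\rceil)\to0.
\]
\item We have $\dd(\cC_n,2)\to0$ if and only if $f_1(\cC_n)=o(\sqrt n)$ and $f_2(\cC_n)=o(n)$.
\end{enumerate}
\end{corollary}

These results rest on new character bounds, which are stated in Section~\ref{s:characters}. The most general one, Theorem~\ref{thm:J}, confirms the exponent conjectured in \cite[Section~2.1]{Tey26a}.

\subsection{From character bounds to cutoff profiles}

We follow the spectral scheme of \cite{Tey20,Tey26a}, which has three steps:
\begin{enumerate}
\item[(1)] show that representations of high level are negligible;
\item[(2)] find the limit of each Fourier coefficient of bounded level;
\item[(3)] read the limiting distance from these coefficients.
\end{enumerate}

The obstacle for classes with $o(n)$ fixed points is (1). Like Larsen and Shalev \cite{LS08}, we cut a diagram along its diagonal into rows and columns and apply the Murnaghan--Nakayama rule. In place of their induction, we encode a ribbon tableau as a word whose letters are these rows and columns. Weighting the letters gives a bound with one factor for each cycle, so that different cycle lengths can be estimated separately.

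This bound loses a factor which can be exponential in the level. For $t\geq3$ we can afford the loss, except at small levels, where character polynomials take over. For $t=2$ the loss is of the same order as the decay that we need. It occurs only for diagrams with a long diagonal, and for these we split off the $2$-cycles and use the hook walk.

For (2), we use \cite{Tey26a} when $t\geq3$ and a count of pairs of involutions when $t=2$. For (3), we show that the distance is carried by the numbers of short cycles. We do not reprove the case $f_1\geq\delta n$, for which we rely on \cite{OTTT25,Tey26a}.

\subsection{Notation}

For $\lambda\vdash n$, we write $d_\lambda$ for the dimension of the corresponding irreducible representation, $\ch^\lambda$ for its character, and $\chi^\lambda=\ch^\lambda/d_\lambda$. The transposed diagram is $\lambda'$, and $\Delta(\lambda)$ is the number of boxes on the diagonal. We call
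\[
r(\lambda)=n-\max(\lambda_1,\lambda_1')
\]
the \emph{level} of $\lambda$. An integer $r$ has at most $e^{3\sqrt r}$ partitions, so at most $2e^{3\sqrt r}$ diagrams of a given size have level $r$. Since $\ch^{\lambda'}=\sgn\cdot\ch^\lambda$, we assume $\lambda_1\geq\lambda_1'$ whenever we bound $|\ch^\lambda|$.

For symmetric functions we follow \cite{Mac95}. Thus $p_i,e_i,h_i,s_\mu$ are the power sum, elementary, complete and Schur functions, $\langle\cdot,\cdot\rangle$ is the Hall scalar product, and $c^\lambda_{\nu\mu}=\langle s_\lambda,s_\nu s_\mu\rangle$. For a permutation $\pi$ we set $p_\pi=\prod_ip_i^{f_i(\pi)}$, so that $\langle s_\mu,p_\pi\rangle=\ch^\mu(\pi)$. The number of standard tableaux of a skew shape is $d_{\lambda\backslash\mu}$. The constants implied by $\lesssim$ and $O(\cdot)$ are universal.

\section{Bounds on characters at all levels}\label{s:characters}

\subsection{General statements}

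For $\sigma\in\kS_n$, Teyssier \cite{Tey26a} introduced
\begin{equation}
M(\sigma)=\max_{i\geq1}f_i(\sigma)^{1/i}\qquad\text{and}\qquad J(\sigma)=\frac{\ln M(\sigma)}{\ln n}\in[0,1].
\end{equation}
He proved that $|\ch^\lambda(\sigma)|\leq C_rd_\lambda^{J(\sigma)}$ for diagrams of fixed level $r$, and conjectured that $J(\sigma)$ is the right exponent for all diagrams.

\begin{theorem}\label{thm:J}
There is a universal constant $C$ such that for every $n\geq5$ and every $\sigma\in\kS_n$,
\begin{equation}
|\ch^\lambda(\sigma)|\leq d_\lambda^{J(\sigma)+C/\ln n}\qquad\text{for all }\lambda\vdash n.
\end{equation}
Conversely, for every such $\sigma$ there is $\lambda\vdash n$ with $d_\lambda>1$ and $|\ch^\lambda(\sigma)|\geq d_\lambda^{J(\sigma)-1/\ln n}$.
\end{theorem}

\begin{remark}
The bounds of \cite{LS08,TT24} have the orbit growth exponent $E(\sigma)\geq J(\sigma)$ in place of $J(\sigma)$. For an involution with $n^\beta$ fixed points, where $1/2\leq\beta<1$, these exponents are $(1+\beta)/2$ and $\beta$ respectively. Bounds of a different form, designed for thick diagrams, were recently proved in \cite{Tey26b}.
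\end{remark}

The error term cannot be dropped in general. For $\lambda=(n-2,2)$ and $\sigma$ of type $2^{n/2}$, we have $\ch^\lambda(\sigma)=n/2\sim\sqrt2\,d_\lambda^{J(\sigma)}$. It can be dropped when there are enough fixed points, as conjectured in \cite[Section~1.1]{OTTT25} for $f_1/\sqrt n\to\infty$.

\begin{theorem}\label{thm:noerror}
There is a universal constant $A_0$ such that, for all $n\geq2$, all $\sigma\in\kS_n$ with $f_1(\sigma)\geq A_0\sqrt n$, and all $\lambda\vdash n$, we have $|\ch^\lambda(\sigma)|\leq d_\lambda^{J(\sigma)}$.
\end{theorem}

\subsection{Statements for applications}

For profiles we need bounds that improve as the level grows. The first one is used for $t\geq3$ and the second one for $t=2$.

\begin{theorem}\label{thm:gain}
For every $K>0$ there are $A,R\geq1$ with the following property. Let $f$ be a real number with $A\sqrt n\leq f\leq n/A$, and set $\gamma=\frac{\ln(n/f)}{\ln n}$. Then for all $\sigma\in\kS_n$ with $f_1(\sigma)\leq f$ and all $\lambda\vdash n$:
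\begin{enumerate}
\item $|\chi^\lambda(\sigma)|\leq d_\lambda^{-\gamma}$;
\item if $r(\lambda)\geq R$, then $|\chi^\lambda(\sigma)|\leq d_\lambda^{-\gamma(1+K/\ln n)}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:sqrt}
For every $A\geq1$ and $\varepsilon\in(0,1)$ there are $C,c>0$ such that, for all $n$, all $\sigma\in\kS_n$ with $f_1(\sigma)\leq A\sqrt n$ and $2f_2(\sigma)\leq(1-\varepsilon)n$, and all $\lambda\vdash n$,
\begin{equation}
|\ch^\lambda(\sigma)|\leq Ce^{-c\,r(\lambda)}\sqrt{d_\lambda}.
\end{equation}
\end{theorem}

\subsection{The Murnaghan--Nakayama rule with weights}

Let $\alpha=(\alpha_1,\ldots,\alpha_m)$ list the cycle lengths of $\sigma$. We view a ribbon tableau as a way to empty $\lambda$ by removing ribbons of lengths $\alpha_m,\ldots,\alpha_1$ in turn, and write $\RT(\lambda,\alpha)$ for the set of these tableaux. The Murnaghan--Nakayama rule expresses $\ch^\lambda(\sigma)$ as a sum of signs indexed by $\RT(\lambda,\alpha)$, so $|\ch^\lambda(\sigma)|\leq|\RT(\lambda,\alpha)|$.

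Assume that $\lambda_1\geq\lambda_1'$, and write $\Delta=\Delta(\lambda)$ and $r=r(\lambda)$. The \emph{arms} and \emph{legs} of $\lambda$ have lengths
\[
a_j=\lambda_j-j+1\quad\text{and}\quad b_j=\lambda_j'-j\qquad(1\leq j\leq\Delta).
\]
Both sequences are strictly decreasing. Let $\ell_1\geq\ell_2\geq\cdots$ be the non-zero terms among these $2\Delta$ numbers. Their sum is $n$, and no value occurs more than twice. We have $\ell_1=a_1=n-r$, and $\ell_j\leq\min(r,n/2)$ for $j\geq2$.

\begin{proposition}\label{prop:weights}
For any positive real numbers $x_1,x_2,\ldots$, one for each $\ell_j$,
\begin{equation}
|\RT(\lambda,\alpha)|\;\prod_jx_j^{\ell_j}\leq\prod_{i\geq1}\Big(\sum_jx_j^i\Big)^{f_i(\sigma)}.
\end{equation}
\end{proposition}

\begin{proof}
Encode $\lambda$ by the set $S=\{\lambda_j-j+1: j\geq1\}\subset\bbZ$. The positive elements of $S$ are the $a_j$, and the non-positive integers outside $S$ are the $-b_j$. Removing a ribbon of length $i$ amounts to replacing an element $z\in S$ by $z-i\notin S$ (see \cite[Section~I.1]{Mac95}). There are three cases.
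\begin{itemize}
\item If $z-i\geq1$, an arm of length $z$ is shortened by $i$.
\item If $z\leq0$, a leg of length $i-z$ is shortened by $i$.
\item Otherwise, an arm of length $z$ and a leg of length $i-z$ both disappear.
\end{itemize}
All other arms and legs keep their lengths.

Give each arm and each leg of $\lambda$ a label, which it keeps when it is shortened. The one of initial length $\ell_j$ gets weight $x_j$. A leg of initial length $0$, if there is one, gets weight $0$. Given a ribbon tableau, we record one label for each ribbon. In the first two cases we record the label that is shortened. In the third case we record the disappearing label of larger weight, choosing the arm if there is a tie. The label of weight $0$ is never recorded. This gives a word $w=(w_1,\ldots,w_m)$.

The word determines the tableau. Indeed, suppose that we know the current labelled configuration and the length $i$ of the next ribbon. If the recorded label is an arm of current length $a$, then $z=a$. If it is a leg of current length $b$, then $z=i-b$.

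Now consider the product of $(\text{weight})^{\text{current length}}$ over the labels that are present. It starts at $\prod_jx_j^{\ell_j}$ and ends at $1$. Removing the ribbon of length $\alpha_s$ divides it by a number which is at most $x_{w_s}^{\alpha_s}$. Hence $\prod_jx_j^{\ell_j}\leq\prod_sx_{w_s}^{\alpha_s}$. We sum this over all tableaux, and bound the right-hand side by the sum over all words.
\end{proof}

\begin{remark}
Equal weights give $|\RT(\lambda,\alpha)|\leq(2\Delta)^m$, which appears in \cite{Tey25}; see also \cite{MSP07}.
\end{remark}

Define
\begin{equation}
H=\sum_j\ell_j\ln\frac n{\ell_j},\qquad L=\frac H{\ln n},\qquad W=\sum_{j\geq2}\sqrt{\ell_j},\qquad P_s=\sum_j\Big(\frac{\ell_j}n\Big)^s.
\end{equation}
We write $W(\lambda)$, and so on, when the diagram must be specified. If $\lambda_1<\lambda_1'$, these quantities are those of $\lambda'$. Taking $x_j=(\ell_j/n)^\theta$ in Proposition~\ref{prop:weights} gives, for every $\theta>0$,
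\begin{equation}\label{eq:master}
\ln|\ch^\lambda(\sigma)|\leq\theta H+\sum_{i\geq1}f_i(\sigma)\ln P_{i\theta}.
\end{equation}

\subsection{Estimates on dimensions and power sums}

The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:W}
W\leq\sqrt{2\Delta r}.
\end{equation}
We also use that, for integers $x,y\geq0$,
\begin{equation}\label{eq:binom}
\binom{x+y}{x}=\sum_i\binom xi\binom yi\leq\sum_i\frac{(xy)^i}{i!^2}\leq e^{2\sqrt{xy}}.
\end{equation}

\begin{lemma}\label{lem:L}
If $r\geq1$, then $L\geq r/\log_2(2r)\geq1$, and $\Delta^2\lesssim L$, and $\sqrt\Delta\,W\lesssim L$.
\end{lemma}

\begin{proof}
Let $\varphi(\ell)=\ell\ln(n/\ell)/\ln n$, so that $L=\sum_j\varphi(\ell_j)$. For $1\leq\ell\leq n/2$,
\begin{equation}\label{eq:phi}
\varphi(\ell)=\frac{\ell\ln(n/\ell)}{\ln(n/\ell)+\ln\ell}\geq\frac{\ell}{\log_2(2\ell)}.
\end{equation}
Summing over the $\ell_j$ with $j\geq2$ proves the first claim.

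We have $\varphi(\ell)\geq\ell/2$ for $\ell\leq\sqrt n$, and $\varphi\gtrsim\sqrt n$ on $[\sqrt n,n/2]$ by concavity. Since $\Delta\leq\sqrt n$, this gives $\varphi(a_j)\gtrsim\Delta-j+1$ for $2\leq j\leq\Delta$. Thus $\Delta(\Delta-1)\lesssim L$, and the second claim follows since $L\geq1$.

If $\ell\leq n^{3/4}$, then $\sqrt{\Delta\ell}\leq\Delta+\ell\leq\Delta+4\varphi(\ell)$. If $n^{3/4}<\ell\leq n/2$, then $\sqrt{\Delta\ell}\leq\ell^{5/6}\lesssim\varphi(\ell)$ by \eqref{eq:phi}. Hence $\sqrt\Delta\,W\lesssim\Delta^2+L\lesssim L$.
\end{proof}

The outer inequality in the next lemma is essentially the bound on virtual degrees of \cite[Theorem~1.5]{TT24}. We also need the middle term, so we give a proof.

\begin{lemma}\label{lem:dim}
There is a universal constant $C_0$ such that, if $r\geq1$,
\begin{equation}
0\leq H-\ln d_\lambda\leq6\sqrt\Delta\,W\leq C_0L.
\end{equation}
In particular, $H\leq2\ln d_\lambda$ when $\ln n\geq2C_0$.
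\end{lemma}

\begin{proof}
Let $N=n!/\prod_j\ell_j!$. The multinomial theorem gives $N\leq e^H$. The sequence $\psi(m)=m!(e/m)^m$ is increasing, and $\psi(m)\leq e\sqrt m\leq e^{\sqrt m}$. Hence $N=e^H\psi(n)/\prod_j\psi(\ell_j)\geq e^{H-W}$.

The dimension formula in Frobenius coordinates is
\[
d_\lambda=\frac{n!}{\prod_j(a_j-1)!\,b_j!}\cdot\frac{\prod_{i<j}(a_i-a_j)(b_i-b_j)}{\prod_{i,j}(a_i+b_j)}.
\]
It can be rewritten as
\[
\frac N{d_\lambda}=\prod_j\Big(1+\frac{b_j}{a_j}\Big)\prod_{i<j}\Big(1+\frac{a_j+b_j}{a_i-a_j}\Big)\Big(1+\frac{a_j+b_j}{b_i-b_j}\Big)\geq1.
\]
The first product is at most $\prod_je^{\sqrt{b_j}}\leq e^W$. In the second one, both denominators are at least $j-i$. By \eqref{eq:binom}, the factors with a given $j\geq2$ therefore contribute at most
\[
\binom{a_j+b_j+j-1}{j-1}^2\leq\exp\left(4\sqrt\Delta\,\big(\sqrt{a_j}+\sqrt{b_j}\big)\right).
\]
Thus $\ln(N/d_\lambda)\leq W+4\sqrt\Delta\,W$. The last inequality of the statement comes from Lemma~\ref{lem:L}.
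\end{proof}

Let $g(z)=(1+z)e^{-z}$. This function decreases from $1$ to $0$ on $[0,\infty)$.

\begin{lemma}\label{lem:P}
Assume that $r\geq1$.
\begin{enumerate}
\item For $s\geq1$, we have $\ln P_s\leq-(s-1)r/n\leq0$.
\item We have $\sqrt n\,\ln P_{1/2}\leq W$.
\item For $0<s<1$, we have $0\leq n^s\ln P_s\leq L$ and $n^s\ln P_s\leq2\sqrt L+g\big(\frac{1-s}4\ln L\big)L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from $P_s\leq(\ell_1/n)^{s-1}$ and $P_{1/2}\leq1+W/\sqrt n$.

For (c), set $\beta=1-s$ and $y_j=\ln(n/\ell_j)>0$. We have $P_s\geq P_1=1$ and
\[
n^s\ln P_s\leq n^s(P_s-P_1)=\sum_j\ell_j^s\big(1-e^{-\beta y_j}\big)\leq\sum_j\ell_j^s\min(1,\beta y_j).
\]
With $\varphi$ as above, $\ell_j=\varphi(\ell_j)(1+(\ln\ell_j)/y_j)$. So the $j$-th term is at most
\[
\varphi(\ell_j)\,\ell_j^{-\beta}(1+\beta\ln\ell_j)=\varphi(\ell_j)\,g(\beta\ln\ell_j).
\]
The first bound follows from $g\leq1$. For the second one, recall that $\varphi(\ell)\leq\ell$ and that no value occurs more than twice. The terms with $\ell_j\leq L^{1/4}$ therefore add up to at most $2\sqrt L$. In all other terms, $g(\beta\ln\ell_j)\leq g(\frac\beta4\ln L)$.
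\end{proof}

\subsection{Character polynomials}

For $\sigma\in\kS_n$, consider the formal series
\begin{equation}
F_\sigma=\prod_{i\geq1}e^{-p_i/i}(1+p_i)^{f_i(\sigma)}.
\end{equation}
If $\mu\vdash r$ and $\lambda=(n-r,\mu)$ is a partition, then
\begin{equation}\label{eq:charpoly}
\ch^\lambda(\sigma)=\langle s_\mu,F_\sigma\rangle.
\end{equation}
This is the Frobenius character formula with the first variable set to $1$; see \cite[Section~I.7, Example~14]{Mac95}. We also have
\begin{equation}\label{eq:dimlow}
d_\lambda\leq\frac{n^r}{r!}d_\mu\leq\frac{n^r}{\sqrt{r!}},\qquad\text{and}\qquad d_\lambda\geq\binom{n-r}{r}d_\mu\geq e^{-4r^2/n}\,\frac{n^r}{r!}d_\mu\quad\text{if }r\leq n/4.
\end{equation}
The lower bound counts the standard tableaux which have $1,\ldots,r$ in their first row.

The next lemma is a one-sided version of \cite[Theorem~2.2]{Tey26a} in which the level may grow.

\begin{lemma}\label{lem:low}
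Let $\lambda=(n-r,\mu)\vdash n$ and $\sigma\in\kS_n$. If $f_1(\sigma)\leq f\leq n$ and $1\leq r\leq f/4$, then
\begin{equation}
|\chi^\lambda(\sigma)|\leq(f/n)^r\exp(7nr^2/f^2).
\end{equation}
\end{lemma}

\begin{proof}
Expand $F_\sigma$ in the variables $p_i$. The absolute values of its coefficients are at most the coefficients of $\exp(\sum_i(f_i+1/i)p_i)$. Moreover $|\langle s_\mu,p_\pi\rangle|\leq d_\mu$ for all $\pi\in\kS_r$. Let
\[
G(z)=\sum_{s\geq0}G_sz^s=\frac1{1-z}\exp\Big(\sum_{i\geq2}f_iz^i\Big).
\]
Then \eqref{eq:charpoly} gives
\[
|\ch^\lambda(\sigma)|\leq d_\mu\sum_{s=0}^r\frac{f^{r-s}}{(r-s)!}G_s\leq d_\mu\frac{f^r}{r!}G(r/f)\leq d_\mu\frac{f^r}{r!}\exp\Big(\frac{2r}f+\frac{nr^2}{2f^2}\Big).
\]
Divide by the lower bound in \eqref{eq:dimlow}, and note that $r/f$ and $r^2/n$ are both at most $nr^2/f^2$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:J}, \ref{thm:noerror} and~\ref{thm:gain}}

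All the upper bounds are trivial when $r=0$, so we assume that $r\geq1$.

\begin{proof}[Proof of Theorem~\ref{thm:J}]
Write $J=J(\sigma)$ and take $\theta=J+1/\ln n$, so that $f_i\leq e^{-i}n^{i\theta}$ for all $i$. By Lemma~\ref{lem:P}, the $i$-th term of the sum in \eqref{eq:master} is at most $0$ if $i\theta\geq1$, and at most $e^{-i}L$ otherwise. With Lemma~\ref{lem:dim} we get
\[
\ln|\ch^\lambda(\sigma)|\leq JH+2L\leq J\ln d_\lambda+(C_0+2)L.
\]
If $\ln n\geq2C_0$, then $L\leq2\ln d_\lambda/\ln n$, and the upper bound holds with $C=2C_0+4$. For smaller $n$ it is trivial, because $C/\ln n\geq1$.

For the converse, let $1\leq i\leq n/2$. The function $p_i$ is a signed sum of the $i$ Schur functions indexed by hooks of size $i$, and $\langle p_i,F_\sigma\rangle=if_i-1$. By \eqref{eq:charpoly}, some $\lambda$ with $\lambda_1=n-i$ satisfies $|\ch^\lambda(\sigma)|\geq|f_i-1/i|$. For this diagram, $n-1\leq d_\lambda\leq n^i$, so $d_\lambda^{1/\ln n}\geq2$.

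If $J>0$, choose $i$ with $f_i=n^{iJ}$. Then $f_i\geq2$, hence $i\leq n/2$, and $|\ch^\lambda(\sigma)|\geq f_i/2\geq d_\lambda^J/2$. If $J=0$, choose $i=2$. Then $\ch^\lambda(\sigma)$ is a non-zero integer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gain}]
Let $B=K+C_0+1$, and choose $z\geq1$ with $e^Bg(z/4)\leq1/2$. Choose $R\geq e^{16z}$ such that every $r\geq R$ satisfies
\[
r/\log_2(2r)\geq\sqrt r\geq16e^{2B}\qquad\text{and}\qquad\sqrt{r!}\geq e^{Kr+1}.
\]
By Lemma~\ref{lem:L}, we then have $L\geq\sqrt r\geq16e^{2B}$ for $r\geq R$. Finally, let $A\geq\max(e^B,e^{16z})$ be large in terms of $R$. The assumption on $f$ gives $n\geq A^4$ and $\ln A/\ln n\leq\gamma\leq1/2$.

\medskip\noindent
\emph{Case 1: $r\geq R$ and $\gamma\ln L\geq z$.} Take $\theta=1-\gamma-B/\ln n$. Then $n^\theta=fe^{-B}\geq\sqrt n$, so $1/2\leq\theta<1$, and the terms with $i\geq2$ in \eqref{eq:master} are at most $0$. By Lemma~\ref{lem:P}~(c),
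\[
f_1\ln P_\theta\leq e^B\big(2\sqrt L+g(z/4)L\big)\leq L.
\]
With Lemma~\ref{lem:dim} we obtain
\[
\ln|\ch^\lambda(\sigma)|\leq(1-\gamma)H-BL+L\leq(1-\gamma)\ln d_\lambda-KL.
\]
This implies (b), since $L\geq\ln d_\lambda/\ln n$ and $\gamma\leq1$.

\medskip\noindent
\emph{Case 2: $r\geq R$ and $\gamma\ln L<z$.} Here $\gamma\ln r<2z$. Since $\ln r\geq16z$, we get $\gamma\leq1/8$, that is, $f\geq n^{7/8}$. Since $\gamma\geq16z/\ln n$, we also get $r\leq n^{1/8}$. For $A$ large it follows that $r\leq f/4$ and $7nr^2/f^2\leq7/\sqrt n\leq\gamma$. Lemma~\ref{lem:low} and \eqref{eq:dimlow} give
\[
|\chi^\lambda(\sigma)|\leq(n^r/e)^{-\gamma}\leq\big(d_\lambda\sqrt{r!}/e\big)^{-\gamma}\leq\big(d_\lambda e^{Kr}\big)^{-\gamma}.
\]
This implies (b), since $d_\lambda^{1/\ln n}\leq e^r$.

\medskip\noindent
\emph{Case 3: $r<R$.} In the first two cases (b) implies (a), so it remains to prove (a) here. If $r=1$, then
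\[
|\ch^\lambda(\sigma)|=|f_1-1|\leq n^{1-\gamma}-1\leq(n-1)^{1-\gamma}=d_\lambda^{1-\gamma}.
\]
Let $2\leq r<R$. If $f\leq n^{3/4}$, then $n/f^2\leq A^{-2}\leq4\gamma A^{-2}$. Otherwise $n/f^2\leq n^{-1/2}\leq\gamma n^{-1/2}\ln n$. For $A$ large, we therefore have $7nr^2/f^2\leq\gamma\ln\sqrt2$ and $r\leq f/4$. Lemma~\ref{lem:low} and \eqref{eq:dimlow} give $|\chi^\lambda(\sigma)|\leq(n^r/\sqrt2)^{-\gamma}\leq d_\lambda^{-\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noerror}]
When $f_1\geq\sqrt n$, we have $J(\sigma)=\ln f_1/\ln n$, and the claim reads
\begin{equation}\label{eq:noerror}
|\chi^\lambda(\sigma)|\leq d_\lambda^{-\ln(n/f_1)/\ln n}.
\end{equation}
Theorem~\ref{thm:gain}~(a), with $K=1$ and $f=f_1$, gives this for $A\sqrt n\leq f_1\leq n/A$. By \cite[Theorem~1.2]{OTTT25}, for each $\delta>0$ there is $n_0(\delta)$ such that \eqref{eq:noerror} holds for all $\lambda$ whenever $n\geq n_0(\delta)$ and $f_1\geq\delta n$. Since $f_1\geq A_0\sqrt n$ forces $n\geq A_0^2$, we may take $A_0=\max(A,n_0(1/A))$.
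\end{proof}

\subsection{Proof of Theorem~\ref{thm:sqrt}}

We will restrict $\lambda$ to a Young subgroup which separates the $2$-cycles of $\sigma$ from its other cycles. A similar splitting is used for fixed points in \cite{OTTT25}. The first two lemmas bound the characters of the two parts.

\begin{lemma}\label{lem:notwo}
For all $A,K>0$ there is $C$ such that, for all $k\geq1$, all $\tau\in\kS_k$ with $f_1(\tau)\leq A\sqrt k$ and $f_2(\tau)=0$, and all $\mu\vdash k$,
\[
|\ch^\mu(\tau)|\leq Ce^{-K\Delta(\mu)^2}\sqrt{d_\mu}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:L}, there is $B$ such that $(B-C_0-1)L\geq K\Delta^2$ for every diagram of positive level. The cases $r(\mu)=0$ and $\ln k<6B$ are covered by taking $C$ large. Otherwise, apply \eqref{eq:master} to $\mu$ with $\theta=1/2-B/\ln k\in[1/3,1/2)$. The terms with $i\geq2$ are at most $0$, and $f_1\leq Ae^Bk^\theta$. Writing $L=L(\mu)$, Lemmas~\ref{lem:dim} and~\ref{lem:P} give
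\[
\ln|\ch^\mu(\tau)|\leq\tfrac12\ln d_\mu+(C_0-B)L+Ae^B\Big(2\sqrt L+g\big(\tfrac18\ln L\big)L\Big).
\]
The last term is $o(L)$ as $L\to\infty$. So it is at most $L$ plus a constant depending on $A$ and $B$.
\end{proof}

\begin{lemma}\label{lem:inv}
For $m$ even and $\nu\vdash m$, we have $|\ch^\nu(2^{m/2})|\leq e^{O(\sqrt{r(\nu)})}\sqrt{d_\nu}$.
\end{lemma}

\begin{proof}
For cycles of length $2$, the theorem of Fomin and Lulov \cite{FL95} states that $|\ch^\kappa(2^j)|\leq2^jj!\sqrt{d_\kappa/(2j)!}$ for all $\kappa\vdash2j$. Since $\binom{2j}j\geq4^j/(2j+1)$, it implies
\begin{equation}\label{eq:FL}
|\ch^\kappa(2^j)|\leq\sqrt{(2j+1)d_\kappa}.
\end{equation}
Let $r=r(\nu)$. The case $r=0$ is trivial, and \eqref{eq:FL} with $\kappa=\nu$ settles the case $r>\sqrt m/4$.

Assume that $1\leq r\leq\sqrt m/4$, and write $\nu=(m-r,\mu)$. We use \eqref{eq:charpoly}, the identity $\exp(-\sum_ip_i/i)=\sum_s(-1)^se_s$, and the Pieri rule. They give
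\[
|\ch^\nu(2^{m/2})|\leq\sum_{j\leq r/2}\ \sum_{\kappa\vdash2j,\ \kappa\subset\mu}\binom{m/2}{j}|\ch^\kappa(2^j)|.
\]
Here $\binom{m/2}j^2\leq\binom m{2j}\leq m^r/r!$ and $d_\kappa\leq d_\mu$. By \eqref{eq:FL} and \eqref{eq:dimlow}, each term is at most $\sqrt{e(r+1)d_\nu}$. There are $e^{O(\sqrt r)}$ terms.
\end{proof}

The next two lemmas bound the multiplicities in the restriction.

\begin{lemma}\label{lem:LR}
If $\mu$ is not empty, then $c^\lambda_{\nu\mu}\leq\exp\big(2\sqrt{2\Delta(\lambda)}\,W(\mu)\big)$.
\end{lemma}

\begin{proof}
After transposing all three diagrams if needed, we may assume that $\mu_1\geq\mu_1'$. Let $a_j$ and $b_j$ be the lengths of the arms and legs of $\mu$. We can build $\mu$ by adding its arms and legs alternately. So by the Pieri rule, $\prod_jh_{a_j}e_{b_j}-s_\mu$ is Schur positive, and
\[
c^\lambda_{\nu\mu}\leq\Big\langle s_\lambda,\,s_\nu\prod_jh_{a_j}e_{b_j}\Big\rangle.
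\]
The right-hand side counts the ways to go from $\lambda$ to $\nu$ by removing horizontal strips of sizes $a_j$ and vertical strips of sizes $b_j$, in any fixed order. We remove the strip of size $a_1$ last, so there is at most one choice for it.

A subdiagram of $\lambda$ has at most $2\Delta(\lambda)$ corners, because each corner ends one of the first $\Delta(\lambda)$ rows or columns. A removable horizontal strip is determined by how many boxes it takes from the row of each corner, and likewise for vertical strips and columns. So there are at most $\binom{\ell+2\Delta(\lambda)}{\ell}$ choices for a strip of size $\ell$, and \eqref{eq:binom} completes the proof.
\end{proof}

\begin{lemma}\label{lem:hook}
Let $\lambda\vdash n$ and $\Delta=\Delta(\lambda)$. If $\mu\subset\lambda$ has size $k\geq\varepsilon n$ and $\Delta(\mu)\leq\varepsilon\Delta/4$, then
\[
d_\mu d_{\lambda\backslash\mu}\leq e^{-\varepsilon\Delta^2/8}d_\lambda.
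\]
\end{lemma}

\begin{proof}
Take a uniform standard tableau of shape $\lambda$, and let $\lambda^{(j)}$ be the shape occupied by $1,\ldots,j$. Then $\bbP(\lambda^{(k)}=\mu)=d_\mu d_{\lambda\backslash\mu}/d_\lambda$. Let $D\subset\lambda$ be the square diagram of side $\Delta$, and let $N_j=|\lambda^{(j)}\cap D|$.

Given $\lambda^{(n)},\ldots,\lambda^{(j)}$, the box containing $j$ is distributed as the endpoint of the hook walk in $\lambda^{(j)}$, by the theorem of Greene, Nijenhuis and Wilf \cite{GNW79}. This walk starts at a uniform box, and jumps to a uniform other box of the current hook until it reaches a corner. Its coordinates never decrease, so it can end in $D$ only if it starts in $D$. Hence $N_{j-1}=N_j-1$ with conditional probability at most $N_j/j$, and $N_{j-1}=N_j$ otherwise.

Now take an urn with $n$ balls, of which $\Delta^2$ are red, and remove the balls in uniform order. Let $U_j$ be the number of red balls when $j$ balls remain. Then $U_n=N_n$, and $U_{j-1}=U_j-1$ with conditional probability exactly $U_j/j$. We can therefore couple the two processes so that $N_j\geq U_j$ for all $j$: whenever they are equal, we let $U$ decrease if $N$ does.

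Every box of $\mu$ lies in one of the first $\Delta(\mu)$ rows or columns. So $|\mu\cap D|\leq2\Delta(\mu)\Delta\leq\varepsilon\Delta^2/2$, whereas $\bbE U_k\geq\varepsilon\Delta^2$. The Chernoff bound for hypergeometric variables \cite[Theorem~2.10]{JLR00} gives
\[
\bbP(\lambda^{(k)}=\mu)\leq\bbP\big(U_k\leq\tfrac12\bbE U_k\big)\leq e^{-\bbE U_k/8}\leq e^{-\varepsilon\Delta^2/8}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sqrt}]
By taking $C$ large, we may assume that $r=r(\lambda)\geq1$ and that $A\sqrt n\leq\varepsilon n/2$. Then $\sum_{i\geq3}if_i\geq\varepsilon n/2$. Write $\Delta=\Delta(\lambda)$, and set $\eta=\varepsilon/(24\sqrt2(A+3))$.

\medskip\noindent
\emph{Case 1: $\Delta\leq\eta\sqrt r$.} Apply \eqref{eq:master} with $\theta=1/2$. Since $i/2-1\geq i/6$ for $i\geq3$, Lemma~\ref{lem:P} gives $\ln|\ch^\lambda(\sigma)|\leq H/2+AW-\varepsilon r/12$. By Lemma~\ref{lem:dim} and \eqref{eq:W},
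\[
\ln\frac{|\ch^\lambda(\sigma)|}{\sqrt{d_\lambda}}\leq(A+3)\Delta\sqrt{2r}-\frac{\varepsilon r}{12}\leq-\frac{\varepsilon r}{24}.
\]

\medskip\noindent
\emph{Case 2: $\Delta>\eta\sqrt r$.} Let $m=2f_2(\sigma)$ and $k=n-m\geq\varepsilon n$. Let $\tau\in\kS_k$ be obtained from $\sigma$ by deleting its $2$-cycles, so that $f_1(\tau)\leq A\varepsilon^{-1/2}\sqrt k$. Restricting to $\kS_m\times\kS_k$ gives
\begin{equation}\label{eq:restrict}
\ch^\lambda(\sigma)=\sum_{\nu\vdash m,\ \mu\vdash k}c^\lambda_{\nu\mu}\,\ch^\nu(2^{m/2})\,\ch^\mu(\tau).
\end{equation}
Only subdiagrams of $\lambda$ contribute, and they have level at most $r$. So there are $e^{O(\sqrt r)}$ non-zero terms. Fix one of them, and let $\xi=\Delta(\mu)/\Delta\in(0,1]$.

Since $c^\lambda_{\nu\mu}d_\nu\leq d_{\lambda\backslash\mu}$, we have
\[
c^\lambda_{\nu\mu}\sqrt{d_\nu d_\mu}\leq\sqrt{c^\lambda_{\nu\mu}}\;\sqrt{d_\mu d_{\lambda\backslash\mu}}.
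\]
By Lemma~\ref{lem:LR} and \eqref{eq:W} applied to $\mu$, the first factor is at most $\exp(2\Delta\sqrt{\xi r})\leq\exp(2\sqrt\xi\,\Delta^2/\eta)$. The second factor is always at most $\sqrt{d_\lambda}$, and Lemma~\ref{lem:hook} improves this when $\xi\leq\varepsilon/4$.

Set $\xi_0=(\varepsilon\eta/64)^2\leq\varepsilon/4$ and $K=(1+2/\eta)/\xi_0^2$. By Lemmas~\ref{lem:notwo} and~\ref{lem:inv}, the absolute value of our term is at most
\[
C'e^{O(\sqrt r)}\sqrt{d_\lambda}\;\exp\left(\Delta^2\Big[\frac{2\sqrt\xi}{\eta}-K\xi^2-\frac\varepsilon{16}\mathbf 1_{\xi\leq\varepsilon/4}\Big]\right),
\]
where $C'$ depends only on $A$ and $\varepsilon$. The bracket is at most $-\varepsilon/32$ if $\xi\leq\xi_0$, and at most $-1$ if $\xi>\xi_0$. Summing in \eqref{eq:restrict}, we conclude that
\[
|\ch^\lambda(\sigma)|\leq C'\exp\big(O(\sqrt r)-\varepsilon\eta^2r/32\big)\sqrt{d_\lambda}.
\]
The theorem follows with $c=\varepsilon\eta^2/64$.
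\end{proof}

\section{Preliminaries for applications to cutoff profiles}

\subsection{Pairs of involutions}

The limits of the Fourier coefficients will be the Schur coefficients of the series
\begin{equation}
\Phi_{u,v}=\exp\Big(\sum_{k\geq1}uv^{k-1}p_k+\sum_{k\geq1}\frac{v^{2k}}{2k}p_k^2\Big).
\end{equation}
For $v=0$ we have $\Phi_{u,0}=e^{up_1}$, so $\langle s_\mu,\Phi_{u,0}\rangle=u^rd_\mu/r!$ for $\mu\vdash r$.

\begin{lemma}\label{lem:pairs}
For all $u,v\geq0$ and $\mu\vdash r$, we have
\[
\frac{r!}{d_\mu}\big\langle s_\mu,\,e^{\sqrt u\,p_1+vp_2/2}\big\rangle^2=\langle s_\mu,\Phi_{u,v}\rangle.
\]
\end{lemma}

\begin{proof}
Set $w(\pi)=u^{f_1(\pi)/2}v^{f_2(\pi)}$ if $\pi^2=\Id$, and $w(\pi)=0$ otherwise. The part of degree $r$ of $e^{\sqrt u\,p_1+vp_2/2}$ is $\frac1{r!}\sum_{\pi\in\kS_r}w(\pi)p_\pi$. The element $\sum_\pi w(\pi)\pi$ is central, so it acts as a scalar in the representation $\mu$. Hence the left-hand side equals
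\[
\frac1{r!\,d_\mu}\Big(\sum_{\pi\in\kS_r}w(\pi)\ch^\mu(\pi)\Big)^2=\Big\langle s_\mu,\ \frac1{r!}\sum_{\pi,\pi'\in\kS_r}w(\pi)w(\pi')\,p_{\pi\pi'}\Big\rangle.
\]
Draw the $2$-cycles of $\pi$ and of $\pi'$ as edges of two colours. The summand is multiplicative over the connected components, which are alternating paths and alternating cycles.

On $k$ labelled points there are $k!$ alternating paths. Each has weight $uv^{k-1}$ and gives one $k$-cycle of $\pi\pi'$. On $2k$ labelled points there are $(2k-1)!$ alternating cycles. Each has weight $v^{2k}$ and gives two $k$-cycles of $\pi\pi'$. By the exponential formula, the second argument of the scalar product is the part of degree $r$ of $\Phi_{u,v}$.
\end{proof}

\begin{remark}
The decomposition into paths and cycles is classical. For short cycles of products of random involutions, see \cite{BG10}. Eberhard and Garzoni \cite{EG22} use the same scaling of $f_1$ and $f_2$ to compute the probability that two random permutations generate a transitive group.
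\end{remark}

\subsection{Approximation by short cycles}

In the rest of the paper, limits may be taken along any infinite set of values of $n$. Let $\cC_n\in\Conj^*(\kS_n)$, let $t_n\geq1$, and let $X_n$ have law $\Unif_{\cC_n}^{*t_n}$. For $\lambda\vdash n$, set
\[
m_\lambda=\bbE\,\ch^\lambda(X_n)=d_\lambda\chi^\lambda(\cC_n)^{t_n}.
\]
Given $u\in[0,\infty)$ and $v\in[0,1]$, we consider the two conditions
\begin{gather}
m_{(n-|\mu|,\mu)}\to\langle s_\mu,\Phi_{u,v}\rangle\quad\text{for every partition }\mu,\label{eq:lowcond}\\
\lim_{R\to\infty}\ \limsup_{n\to\infty}\sum_{\lambda\vdash n\,:\,r(\lambda)>R}m_\lambda^2=0.\label{eq:highcond}
\end{gather}

\begin{lemma}\label{lem:cycles}
Fix $R\geq1$. Under \eqref{eq:lowcond}, the vector $(f_k(X_n))_{k\leq R}$ converges in law to $(Z_k^{u,v})_{k\leq R}$. For a uniform element of either coset of $\kA_n$, the limit is $(Z_k^{0,0})_{k\leq R}$.
\end{lemma}

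\begin{proof}
By \eqref{eq:charpoly}, condition \eqref{eq:lowcond} says that $\bbE F_{X_n}\to\Phi_{u,v}$ coefficient by coefficient. Therefore
\[
\bbE\prod_k(1+p_k)^{f_k(X_n)}\to\Phi_{u,v}\prod_ke^{p_k/k}=\bbE\prod_k(1+p_k)^{Z_k^{u,v}},
\]
where the equality follows from \eqref{eq:Z}. The $p_k$ are algebraically independent, so all joint factorial moments converge. The $Z_k^{u,v}$ have exponential moments, and the method of moments applies.

On a coset of $\kA_n$, every character other than the trivial and sign characters has mean $0$. So the same argument applies there with $\Phi_{0,0}=1$.
\end{proof}

Fulman \cite{Ful24} computes moments of the number of fixed points from characters in this way. For products of two permutations with $u=v=0$, the convergence of short cycles is due to Kammoun and Maïda \cite{KM20}.

\begin{proposition}\label{prop:approx}
Assume \eqref{eq:lowcond}. If \eqref{eq:highcond} holds, or if $v=1$, then $\dd(\cC_n,t_n)\to\Psi(u,v)$.
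\end{proposition}

\begin{proof}
Write $\kE=\kE(\cC_n,t_n)$. Let $D_{n,R}$ be the total variation distance between the laws of $(f_k)_{k\leq R}$ under $\Unif_{\cC_n}^{*t_n}$ and under $\Unif_\kE$. By Lemma~\ref{lem:cycles}, it converges to the distance $\Psi_R$ between the first $R$ coordinates of $Z^{u,v}$ and of $Z^{0,0}$. Moreover $\Psi_R$ increases to $\Psi(u,v)$. Since $\dd(\cC_n,t_n)\geq D_{n,R}$, we get $\liminf\dd(\cC_n,t_n)\geq\Psi(u,v)$.

By the Borel--Cantelli lemmas, almost surely $Z_k^{u,1}\geq2$ for infinitely many $k$, while $Z_k^{0,0}\geq2$ for only finitely many $k$. So $\Psi(u,1)=1$, which settles the case $v=1$.

Now assume \eqref{eq:highcond}. By Fourier inversion, the density of $X_n$ with respect to $\Unif_\kE$ is $\rho=\frac12\sum_\lambda m_\lambda\ch^\lambda$. Write $\rho=\rho_{\leq R}+\rho_{>R}$ according to the level of $\lambda$. The terms indexed by $\lambda$ and $\lambda'$ are equal on $\kE$ and opposite outside $\kE$. So $\rho_{>R}$ vanishes outside $\kE$, and orthonormality of characters gives
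\begin{equation}\label{eq:parseval}
\|\rho_{>R}\|_2^2=\frac12\sum_{r(\lambda)>R}m_\lambda^2,
\end{equation}
where norms are taken with respect to $\Unif_\kE$.

For $n>2R+1$, we have $\rho_{\leq R}=\sum_{\lambda_1\geq n-R}m_\lambda\ch^\lambda$ on $\kE$. By \eqref{eq:charpoly}, this is a function of $f_1,\ldots,f_R$. Let $\bar\rho$ be the conditional expectation of $\rho$ given $f_1,\ldots,f_R$. It is the best $L^2$ approximation of $\rho$ by such a function, so $\|\rho-\bar\rho\|_2\leq\|\rho_{>R}\|_2$. Hence
\[
\dd(\cC_n,t_n)=\tfrac12\|\rho-1\|_1\leq\tfrac12\|\bar\rho-1\|_1+\tfrac12\|\rho-\bar\rho\|_2\leq D_{n,R}+\tfrac12\|\rho_{>R}\|_2.
\]
We conclude by letting $n\to\infty$ and then $R\to\infty$.
\end{proof}

\subsection{A lower bound}

The following standard second moment argument covers the case $u=\infty$.

\begin{lemma}\label{lem:lower}
Let $\cC\in\Conj^*(\kS_n)$ and $t\geq0$. If $u=n(f_1(\cC)/n)^t>0$, then $\dd(\cC,t)\geq1-8/u$.
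\end{lemma}

\begin{proof}
Let $N$ be the number of points fixed by all $t$ factors. Then $\bbE N=u$, and
\[
\bbE[N(N-1)]=n(n-1)\Big(\frac{f_1(f_1-1)}{n(n-1)}\Big)^t\leq u^2.
\]
So $N$ has variance at most $u$, and the product has at least $u/2$ fixed points with probability at least $1-4/u$. On a coset of $\kA_n$ the mean number of fixed points is at most $2$, so the same event has probability at most $4/u$.
\end{proof}

\section{Cutoff profiles for arbitrary conjugacy classes}

\subsection{Setup}

We keep the notation of the previous section, and set $u_n=n(f_1(\cC_n)/n)^{t_n}$. We check the two conditions separately for $t_n\geq3$ and for $t_n=2$.

\begin{proposition}\label{prop:three}
Assume that $t_n\geq3$, that $f_1(\cC_n)=o(n)$, and that $u_n\to u<\infty$. Then \eqref{eq:lowcond} holds with $v=0$, and \eqref{eq:highcond} holds.
\end{proposition}

\begin{proof}
Let $f=\max(f_1(\cC_n),n^{3/5})$ and $\gamma=\ln(n/f)/\ln n$. For any fixed $A$, we have $A\sqrt n\leq f\leq n/A$ when $n$ is large, so Theorem~\ref{thm:gain} applies. Let $\tilde u_n=n(f/n)^{t_n}$. Since $t_n\geq3$, we have $u_n\leq\tilde u_n\leq\max(u_n,n^{-1/5})$. Therefore
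\[
\tilde u_n\to u\qquad\text{and}\qquad\gamma t_n=1-\frac{\ln\tilde u_n}{\ln n}.
\]

Let $a=\ln(u+2)$, and apply Theorem~\ref{thm:gain}~(b) with $K=a+2$. For $n$ large and $r=r(\lambda)\geq R$,
\[
|m_\lambda|\leq d_\lambda^{1-(1-a/\ln n)(1+K/\ln n)}\leq d_\lambda^{-1/\ln n}.
\]
By Lemmas~\ref{lem:dim} and~\ref{lem:L}, it follows that $m_\lambda^2\leq e^{-L}\leq e^{-r/\log_2(2r)}$. The series $\sum_re^{3\sqrt r-r/\log_2(2r)}$ converges, which proves \eqref{eq:highcond}.

Now fix $\mu\vdash r\geq1$, and let $\lambda=(n-r,\mu)$. If $u=0$, then Theorem~\ref{thm:gain}~(a) gives $|m_\lambda|\leq d_\lambda^{\ln\tilde u_n/\ln n}$. This tends to $0$, since $d_\lambda\geq n-1$.

If $u>0$, we use \cite[Corollary~2.4]{Tey26a}. It states that $m_\lambda\to e^{-rb}d_\mu/r!$, provided that $f_1/\sqrt n\to\infty$ and $t_n=(\ln n+b+o(1))/\ln(n/f_1)$ for a real number $b$. The second hypothesis holds with $b=-\ln u$. The first holds because $f_1=n(u_n/n)^{1/t_n}\geq u_n^{1/3}n^{2/3}$ for $n$ large. In both cases $m_\lambda\to u^rd_\mu/r!=\langle s_\mu,\Phi_{u,0}\rangle$.
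\end{proof}

\begin{proposition}\label{prop:two}
Assume that $t_n=2$, that $u_n\to u<\infty$, and that $2f_2(\cC_n)/n\to v$. Then \eqref{eq:lowcond} holds. If $v<1$, then \eqref{eq:highcond} holds as well.
\end{proposition}

\begin{proof}
Let $\sigma_n\in\cC_n$. We have $f_1/\sqrt n\to\sqrt u$, $f_2/n\to v/2$, and $f_i/n^{i/2}\to0$ for $i\geq3$. So after the substitution $p_i\mapsto n^{-i/2}p_i$, the series $F_{\sigma_n}$ converges coefficient by coefficient to $e^{\sqrt u\,p_1+vp_2/2}$. For $\mu\vdash r$ and $\lambda=(n-r,\mu)$, formula \eqref{eq:charpoly} therefore gives
\[
n^{-r/2}\,\ch^\lambda(\sigma_n)\to\big\langle s_\mu,\,e^{\sqrt u\,p_1+vp_2/2}\big\rangle.
\]
By \eqref{eq:dimlow}, $d_\lambda\sim n^rd_\mu/r!$. Since $m_\lambda=\ch^\lambda(\sigma_n)^2/d_\lambda$, Lemma~\ref{lem:pairs} gives \eqref{eq:lowcond}.

If $v<1$, then Theorem~\ref{thm:sqrt} gives $m_\lambda^2\leq C^4e^{-4c\,r(\lambda)}$ for all $\lambda$ when $n$ is large. This proves \eqref{eq:highcond}.
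\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main}, Theorem~\ref{thm:two}, and Corollary~\ref{cor:conj}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $\Psi(\cdot,0)$ is continuous on $[0,\infty]$. By passing to subsequences, it is therefore enough to prove that $\dd(\cC_n,t_n)\to\Psi(u,0)$ when $t_n\geq3$, $u_n\to u\in[0,\infty]$, and $f_1(\cC_n)/n$ converges.

If $u=\infty$, this follows from Lemma~\ref{lem:lower}. If $u<\infty$ and $f_1(\cC_n)=o(n)$, it follows from Propositions~\ref{prop:three} and~\ref{prop:approx}. If $0<u<\infty$ and $f_1(\cC_n)\geq\delta n$ for some $\delta>0$, it is Theorem~\ref{thm:known}.

There remains the case where $u=0$ and $f_1(\cC_n)\geq\delta n$. Fix $\varepsilon\in(0,1)$, and let $s_n$ be the first time at which $n(f_1/n)^{s_n}\leq\varepsilon$. Then $n(f_1/n)^{s_n}\in[\delta\varepsilon,\varepsilon]$, and $s_n\leq t_n$ for $n$ large. The distance $\dd(\cC_n,\cdot)$ is non-increasing. So Theorem~\ref{thm:known}, applied along subsequences, gives
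\[
\limsup\dd(\cC_n,t_n)\leq\limsup\dd(\cC_n,s_n)\leq\sup_{x\leq\varepsilon}\Psi(x,0)\leq\varepsilon.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
For $t_n=2$ we have $u_n=f_1(\cC_n)^2/n$. If $u=\infty$, apply Lemma~\ref{lem:lower}. Otherwise, apply Propositions~\ref{prop:two} and~\ref{prop:approx}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conj}]
(a) At the first time we have $u_n\geq n^\varepsilon$, and Lemma~\ref{lem:lower} applies. At the second time we have $u_n\leq n^{-\varepsilon}$. This time is at least $3$ because $t_{\cC_n}\geq2$, so Theorem~\ref{thm:main} applies.

(b) For finite $u$, the variable $Z_1^{u,v}$ has mean $1+u$ and variance $1+u+v^2$. So $\Psi(u,v)=0$ if and only if $u=v=0$. We conclude by applying Theorem~\ref{thm:two} along subsequences.
\end{proof}

\subsection{Estimates in other distances}\label{s:L2}

Let $\dd_2(\cC,t)=\|\rho-1\|_2$ be the $L^2$ distance to stationarity, where $\rho$ is the density of $\Unif_\cC^{*t}$ with respect to $\Unif_{\kE(\cC,t)}$. Its profile for $f_1\geq\delta n$ is given in \cite{Tey26a}.

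\begin{proposition}\label{prop:L2}
In the setting of Proposition~\ref{prop:three} (where $v=0$), or of Proposition~\ref{prop:two} with $v<1$,
\begin{equation}
1+\dd_2(\cC_n,t_n)^2\to\prod_{k\geq1}\frac1{\sqrt{1-v^{4k}}}\exp\Big(\frac{k\,u^2v^{2k-2}}{1-v^{2k}}\Big).
\end{equation}
For $v=0$ the limit is $e^{u^2}$.
\end{proposition}

\begin{proof}
By \eqref{eq:parseval} with $R=0$, together with \eqref{eq:lowcond} and \eqref{eq:highcond}, the left-hand side converges to $\sum_\mu\langle s_\mu,\Phi_{u,v}\rangle^2=\langle\Phi_{u,v},\Phi_{u,v}\rangle$. The Hall scalar product is the $L^2$ scalar product obtained by setting $p_k=\sqrt k\,\zeta_k$, where the $\zeta_k$ are independent standard complex Gaussian variables. For real $x$ and $0\leq y<1$, a Gaussian integral gives
\[
\bbE\big|e^{x\zeta_k+y\zeta_k^2/2}\big|^2=(1-y^2)^{-1/2}\,e^{x^2/(1-y)}.
\]
Take $x=\sqrt k\,uv^{k-1}$ and $y=v^{2k}$, and multiply over $k$.
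\end{proof}

\begin{corollary}
Assume that $f_1(\cC_n)\geq\sqrt n$ and $f_1(\cC_n)=o(n)$. Then for every $\varepsilon\in(0,1)$,
\[
\dd_2(\cC_n,\lfloor(1-\varepsilon)t_{\cC_n}\rfloor)\to\infty\qquad\text{and}\qquad\dd_2(\cC_n,\lceil(1+\varepsilon)t_{\cC_n}\rceil)\to0.
\]
\end{corollary}

\begin{proof}
The second limit is Proposition~\ref{prop:L2} with $u=v=0$. For the first one, let $t_n=\lfloor(1-\varepsilon)t_{\cC_n}\rfloor$, which is at most $\ln n$ for $n$ large. By \eqref{eq:parseval},
\[
\dd_2(\cC_n,t_n)\geq m_{(n-1,1)}=(n-1)\Big(\frac{f_1-1}{n-1}\Big)^{t_n}\sim u_n\geq n^\varepsilon.\qedhere
\]
\end{proof}

The same two limits are proved for $f_1\geq\delta n$ in \cite[Theorem~1.3]{OTTT25}. So $L^2$ cutoff holds for all non-trivial classes with at least $\sqrt n$ fixed points.

\end{document}
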